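\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\Ein}{\mathbf{Ein}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PSL}{PSL}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Non-singular essential vector fields on compact Lorentz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

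\begin{abstract}
We prove that a smooth compact Lorentz manifold of dimension at least $4$ which carries a nowhere vanishing essential conformal vector field is conformally flat on a non-empty open subset. The metric need not be analytic, and no other symmetry is required.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group of conformal transformations of a pseudo-Riemannian manifold is \textit{essential} if it preserves no smooth metric in the conformal class. A conformal vector field is essential if its flow is. Around 1970, Ferrand and Obata settled a conjecture of Lichnerowicz on such groups.

\begin{thm*}[\cite{ferrand}, \cite{obata}]
A compact Riemannian manifold whose conformal group is essential is conformally diffeomorphic to the round sphere.
\end{thm*}

Lorentz signature offers many more examples. Consider the Hopf manifold $(\R^{1,n-1}\setminus\{0\})/\la 2\,\mathrm{id}\ra$. The product of the flow of homotheties with a unipotent flow of $O(1,n-1)$ is essential and has no singular point (\cite{dfmpz}, \S 2.1), whereas an essential flow of the sphere always has one. Frances found essential flows on infinitely many compact manifolds in each dimension \cite{frances05}. All these examples are conformally flat. D'Ambra and Gromov had asked whether this is a general fact \cite{dag}. The answer is negative in higher signature \cite{frances15}, and the remaining case is called the \textit{Lorentzian Lichnerowicz conjecture}. For vector fields it reads as follows.

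\begin{conj*}[\cite{dfmpz}, Conjecture 2]
A compact Lorentz manifold of dimension at least $3$ with an essential conformal vector field is conformally flat.
\end{conj*}

One line of work assumes that the group is large. Pecastaing listed the semi-simple groups that can act \cite{pec15}, and proved conformal flatness when one of them is essential \cite{pec18}. He also obtained a conformally flat open subset when a non-abelian connected nilpotent group is essential \cite{pec23}. These results rest on versions of Zimmer's embedding theorem, which says nothing about a single flow.

A second line assumes that the metric is analytic. The conjecture is then known in dimension $3$ \cite{fm23} and for finite fundamental group \cite{mp}. In any dimension, Dumitrescu, Frances, Melnick, Pecastaing and Zeghib, building on \cite{fm13}, proved that a conformal vector field of a compact, analytic, non conformally flat Lorentz manifold is inessential near each of its zeros \cite{dfmpz}. Near any other point this is automatic. So when the field has no zero, essentiality is a purely global phenomenon, and there is no isotropy to start from. Our main result treats this case, for smooth metrics.

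\begin{thm}\label{thm:main}
Let $(M^n,g)$, $n\geq4$, be a smooth compact connected Lorentz manifold, and let $X$ be a nowhere vanishing conformal vector field. If $X$ is essential, then some non-empty open subset of $M$ is conformally flat.
\end{thm}

Wherever $X$ is not lightlike, it preserves $g/|g(X,X)|$. The problem is therefore concentrated on the set where $X$ is lightlike, and most of our work goes into the following description of it.

\begin{thm}\label{thm:locus}
Let $M$ and $X$ be as above. Assume that no non-empty open subset of $M$ is conformally flat, and that the flow of $X$ is not relatively compact in $\Conf(M,[g])$. Then $X$ is nowhere timelike. The set where it is lightlike is a finite, possibly empty, union of closed Lorentz submanifolds. On each of them, $X^\perp$ is tangent to a foliation with dense leaves.
\end{thm}

Such submanifolds do occur. Let $\Gamma$ be a uniform lattice of $\PSL(2,\R)$ and $N$ a compact Riemannian manifold. On $\PSL(2,\R)/\Gamma\times N$, add to the horocyclic vector field a Killing field of $N$ having zeros.

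Theorem \ref{thm:main} falls short of the conjecture in two respects: it leaves aside vector fields with zeros, and it gives flatness on an open subset only. The second restriction disappears if the Weyl tensor has the unique continuation property, for instance if the metric is quasi-analytic.

The proof goes as follows. The divergence of the flow produces lightlike hypersurfaces, which cut out a lamination on the lightlike locus of $X$. The minimal sets of this lamination have codimension one in a smooth manifold, so the theory of Denjoy, Sacksteder and Duminy applies to them. We use it first to bound the conformal factor of the flow, and then to prove Theorem \ref{thm:locus}. The invariant metric is built from the curvature along the leaves. The construction of the hypersurfaces adapts Zeghib's theory of approximate stability \cite{zeghib}, and uses Frances' method of reading conformal dynamics on developments of curves \cite{frances12}.

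\subsection*{Conventions and notations}

All objects are smooth, and paths are piecewise smooth. Unless otherwise stated, norms and lengths refer to fixed auxiliary Riemannian metrics. We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ for $a\lesssim b\lesssim a$. For a conformal map $f$, we define $\lambda_f>0$ by $f^*g=\lambda_f^2g$. The Weyl tensor is $W$, and ``flat'' applied to an open subset of $M$ means conformally flat. In a frame $(\ell,e_1,\dots,e_{n-2},N)$ with $\ell,N$ null and orthogonal to the $e_i$, the \textit{weight} of a component of $W$ is the number of arguments $\ell$ minus the number of arguments $N$. Finally, $(a\wedge b)z=\la b,z\ra a-\la a,z\ra b$.

\section{Background}

\subsection{The tractor bundle}

We use the Cartan connection of $[g]$ in its linear form (\cite{beg}, \cite{cap}). The \textit{tractor bundle} $\T\to M$ has a scalar product of signature $(2,n)$ and a metric connection $\nabla$, with curvature $\kappa$. The metric $g$ splits it as $\R\e\oplus TM\oplus\R\f$, where $\e,\f$ are null and orthogonal to $TM$, and $\la\e,\f\ra=1$. We have $\nabla_v\e=v$, and the $TM$-component of the derivative of a vector field is its Levi-Civita derivative. The curvature kills $\e$ and acts on $\e^\perp/\R\e\simeq TM$ as $W$. Its remaining component is the Cotton tensor, a multiple of the divergence of $W$.

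A conformal map $f$ acts on $\T$, preserving $\nabla$ and the scalar product. At a point $x$, with $\lambda=\lambda_f(x)$, there is $b\in T_xM$ such that
\begin{equation}\label{eq:model}
f_*\big(\e+v-\tfrac12g(v,v)\f\big)=\lambda^{-1}\big(\delta(v)\e+D_xf(v+g(v,v)b)-\tfrac12\lambda^2g(v,v)\f\big),
\end{equation}
where $\delta(v)=1+2g(b,v)+g(b,b)g(v,v)$. In particular $f_*\e=\lambda^{-1}\e$, and $f_*v=\lambda^{-1}Df(v)$ modulo $\e$. The action on the Cartan bundle is proper. So, $M$ being compact, a sequence $(f_k)$ is relatively compact as soon as $f_{k*}$ is bounded at some points $x_k$.

A conformal vector field $X$, with flow $\phi^t$, defines a $\phi^t$-invariant section $A$ of $\mathfrak{so}(\T)$ such that the Lie derivative along $X$ is $\nabla_X-A$. It satisfies
\[
A\e=X \bmod \e,\qquad \nabla_vA=\kappa(v,X).
\]

Let $\Ein_x$ be the space of null lines of $\T_x$. The \textit{development} of a path $c$ starting at $x$ is the path $\hat c$ of $\Ein_x$ obtained by transporting the line $\R\e$ back to $x$. The development of $f\circ c$ is $f_*\hat c$. By compactness there is $\epsilon_0>0$ such that every path from $[\e]$ of length $l\leq\epsilon_0$ is the development of a path of length $O(l)$. We call such paths \textit{short}, and we will constantly use the following principle.
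\begin{quote}
\textit{If $c$ has bounded length and $f_*\hat c$ is short, then $f_*$ at the end of $c$ differs from $f_*$ at $x$ by bounded parallel transports.}
\end{quote}
Recall that the length of a semi-algebraic arc of bounded degree is controlled by its diameter.

\subsection{Minimal sets in codimension one}\label{ss:minimal}

Let $\theta$ be a non-singular $1$-form on a manifold $\A$. Let $Y\subset\A$ be a compact union of complete hypersurfaces tangent to $\ker\theta$, each of them dense in $Y$. Issuing curves tangent to $\ker\theta$ from a transversal gives smooth charts in which $Y$ is a union of plaques. So the holonomy of $Y$ is generated by finitely many smooth diffeomorphisms between intervals. There are three possibilities: $Y$ is open, $Y$ is a compact leaf, or $Y$ is \textit{exceptional}, that is, transversally a Cantor set. In the last case, a leaf through an endpoint of a gap is a \textit{border leaf}. It is quasi-isometric to the graph of the orbit of this endpoint.

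\begin{thm*}[Duminy; see \cite{cc} and \cite{navas}, Chapter 3]
Let a pseudo-group of $C^2$ diffeomorphisms of a $1$-manifold have an exceptional minimal set, on which it is compactly generated. Then the orbit of an endpoint of a gap has infinitely many ends. In particular, so does a border leaf.
\end{thm*}

The next lemma is a classical distortion estimate.

\begin{lem}\label{lem:arms}
Let $\Sigma$ be a border leaf, and write $d\theta=2\omega\wedge\theta$ along $\Sigma$. Outside a compact subset of $\Sigma$, we have $\omega=d\log h$, where $h>0$ tends to $0$ at infinity.
\end{lem}

\begin{proof}
The derivative of the holonomy along a path is $\exp(2\int\omega)$. The periods of $\omega$ form a discrete group. Otherwise, linearize a hyperbolic holonomy germ and conjugate the other germs by its powers: the Cantor set would be locally invariant under a dense group of dilations.

The gaps adjacent to the plaques of $\Sigma$ are disjoint, so their lengths $w$ are summable. If a generator maps a small gap of length $w$ to a gap of length $w'$, the logarithm of its derivative is $\log(w'/w)+O(w)$. Remove a large finite set of plaques. Simple cycles of the remaining plaques have small periods, hence zero periods. Thus $\omega=d\log h$ there, and simple chains give $h^2\asymp w$.
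\end{proof}

We will confront Duminy's theorem with the following statement. Step (a) of the proof is Carri\`ere's argument for Riemannian flows \cite{carriere}.

\begin{prop}\label{prop:ends}
Let $X$ be a unit vector field on a connected complete Riemannian manifold $\Sigma$, and call horizontal the vectors orthogonal to $X$. Assume that, outside a compact set $K$, the orbits of $X$ have a transverse Euclidean structure for which the Euclidean norm of a horizontal vector is at least its Riemannian norm. Then $\Sigma$ has finitely many ends.
\end{prop}

\begin{proof}
We may assume $K\neq\emptyset$. Let $\Sigma'=\{d(\cdot,K)\geq1\}$ and $S=\{d(\cdot,K)=1\}$. A horizontal path of Euclidean length $\epsilon<1$ can be slid along any orbit segment in $\Sigma'$, and its Riemannian length stays at most $\epsilon$. So \textit{nearby orbits stay close for as long as one of them stays in $\Sigma'$.} We use this throughout.

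(a) \textit{A half-orbit contained in $\Sigma'$ is proper or relatively compact.} Lift it to the bundle of transverse orthonormal frames, where the holonomy is isometric. Suppose that it accumulates at $z$, and let $B'\subset B$ be small concentric balls around $z$. Choose a fine finite net in the set of its visits to $B$. Each point of the net visits $B'$ later. Every visit to $B$ is close to a point of the net, so it is followed by another visit within bounded time.

(b) Let $B$ now be the set of points of $\Sigma'$ whose orbit meets $S$. If a half-orbit starting on $S$ leaves $\Sigma'$, its neighbours do so in bounded time. If it does not, its neighbours stay close to it. As $S$ is compact, $B$ lies within bounded distance of $S$ and of finitely many half-orbits in $\Sigma'$. By (a), $B$ accumulates on finitely many ends.

(c) Let $U$ be the closed set of points whose orbit lies in $\Sigma'$. Each half-orbit in $U$ is bounded or converges to an end, and its behaviour is locally constant on $U$. Let $D\subset U$ be the union of the bounded orbits, and let $\mathfrak e$ be an end on which $B$ does not accumulate. The set of points of $U$ with a half-orbit converging to $\mathfrak e$ is closed. It is also open, since a nearby orbit converges to $\mathfrak e$ and hence cannot meet $S$. So it is empty. Take a connected neighbourhood $V\subset U$ of $\mathfrak e$ with compact frontier. Its half-orbits converge to at most two ends, and we shrink $V$ to avoid these. The orbits through $\partial V$ then meet $V$ in a bounded set. The other orbits meeting $V$ stay in $V$, so they are bounded. Thus $V\subset D$.

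(d) It remains to count the ends with a neighbourhood in $D$. An orbit in $\partial D$ has a point of $S\cap D$ in its closure, so $\partial D$ is compact. For $y\in D$, let $d_0(y)$ be the infimum of the Euclidean lengths of paths from $y$ to $\partial D$. By sliding, horizontal paths suffice, so $d_0$ is proper. Each of our ends therefore contains a horizontal straight ray $c$ starting on $\partial D$, with $d_0(c(t))=t$. Move its initial condition along a path of small length $\epsilon$, and let $c_s$ be the corresponding horizontal straight lines. The path $s\mapsto c_s(t)$ has Euclidean length $O(\epsilon(1+t))$. For $t\geq1$ it thus stays in $\{d_0\geq t/2\}$. So all the $c_s$ converge to the same end. The space of initial conditions is compact, and the proposition follows.
\end{proof}

\section{Proof of the main theorem}

From now on, $(M^n,g)$ is compact and connected, $n\geq4$, and \textit{no non-empty open subset is flat}. The conformal vector field $X$ has no zero. We write $\phi^t$ for its flow and
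\[
\lambda_t=\lambda_{\phi^t},\qquad\rho=g(X,X),\qquad Z=\{\rho=0\},
\]
so that $\rho\circ\phi^t=\lambda_t^2\rho$. We must find an invariant metric in $[g]$. If the flow is relatively compact, averaging gives one. So we assume that $\phi^t\to\infty$ as $|t|\to\infty$.

Sections \ref{ss:growth} to \ref{ss:shear} contain the tools. We bound $\lambda_t$ in Section \ref{ss:bounded}, prove Theorem \ref{thm:locus} in Section \ref{ss:locus}, and build the metric in Section \ref{ss:metric}.

\subsection{Growth of derivatives}\label{ss:growth}

The degenerations appearing in the next proof were studied locally in \cite{frances12}. At a zero of an analytic vector field, they are the balanced singularities of \cite{mp} and \cite{dfmpz}.

\begin{prop}\label{prop:growth}
If $f_k\to\infty$ in $\Conf(M,[g])$, then $\|D_xf_k\|\to\infty$ uniformly in $x$.
\end{prop}

\begin{proof}
Suppose that $D_{x_k}f_k$ is bounded. We pass to subsequences freely.

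\textit{There is a point $x$ with $W_x\neq0$, at which $\lambda_{f_k}\to0$ and $\lambda_{f_k}f_{k*}$ is bounded.} Write \eqref{eq:model} at $x_k$, and consider the paths with development $s\mapsto sv$, $s\in[0,1]$, in this chart. If $b_k$ is bounded, then $\lambda_{f_k}(x_k)\to0$ by properness, and we let $v$ vary in a small ball. If $b_k\to\infty$, we let $v$ vary in an open set of small vectors on which $g(b_k,v)\gtrsim|b_k|$, $|g(v,v)|\gtrsim1$ and $g(b_k,b_k)g(v,v)\geq0$. In both cases the image arcs have diameter $O(|v|)$, so they are short, and $\delta_k(v)$ dominates the coefficients in the parenthesis of \eqref{eq:model}. The conformal factor at the endpoint is comparable to $\lambda_{f_k}(x_k)/\delta_k(v)$, which tends to $0$. The endpoints fill an open set, in which we choose $x$.

Now $f_k(x)\to y$, and at $x$ we have $b_k\to b$ and $Df_k\to g(\ell,\cdot)\,m$ with $\ell,m$ null. For a null vector $v$, let $Q(v)$ be the norm of the endomorphism $W(\cdot,v)v$ of $v^\perp/\R v$. This is a conformal invariant, homogeneous of degree $2$, which vanishes on a whole null cone only if $W$ does. So $\ell\neq0$ and $Q(m)>0$. By \eqref{eq:model}, $f_{k*}$ converges on $\{\la q,\cdot\ra\neq0\}\subset\Ein_x$ to the map $z\mapsto w(z)m$, where
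\[
w(z)=\frac{\la p,z\ra}{\la q,z\ra},\qquad p=\ell-2g(\ell,b)\e,\qquad q=\f+2b-2g(b,b)\e .
\]
The vectors $p,q$ span a totally isotropic plane.

Transport $p$ and $q$ along a path from $x$, and consider $w=w(\e)$ along it. Call the path admissible if $\la q,\e\ra\neq0$ and the variation of $w$ is less than a small $\epsilon_1$. The images of an admissible path converge to a path in the null geodesic tangent to $m$, with parameter $w$. The invariance of $Q$ then gives $|dw|\leq C$ at its endpoint, where $C$ does not depend on the path.

Let $x'$ be the end of an admissible path on which $w=0$. In a ball of uniform radius around $[\e]\in\Ein_{x'}$, a radial segment extends this path admissibly up to the first zero of $\la q,\cdot\ra$. Since $w$ stays bounded, such a zero lies on the projective line spanned by $p$ and $q$. But $\la q,\cdot\ra$ changes sign near each of its zeros. If it vanished in the ball, an open set of radial segments would meet this line, which is impossible.

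It follows that every segment of the maximal null geodesic $\gamma$ tangent to $\ell$ is admissible, with $w=0$. Moreover, for small $r$, we have $\limsup d(f_k,y)\lesssim r$ uniformly on each ball of radius $r$ centred on $\gamma$. Finitely many of these balls cover $\gamma$. So for large $k$ the maximal null geodesic $f_k(\gamma)$ lies in a small ball, which is absurd.
\end{proof}

If $X_x$ were timelike, we would have $\|D_x\phi^t\|\lesssim|X_{\phi^tx}|$. Hence $\rho\geq0$ on $M$.

\subsection{Lightlike hypersurfaces}\label{ss:leaves}

Let $\mathcal C$ be the bundle of pairs $(x,p)$, where $p\subset\e^\perp$ is a null line of $\T_x$ other than $\R\e$. We also write $p$ for a generator. Such a pair defines a null line $L\subset T_xM$ and the hyperplane $F=L^\perp=\{v:\la p,v\ra=0\}$. Lifting $F$ by $\nabla$ gives a distribution on $\mathcal C$. Its maximal integral manifolds, when they exist, are called \textit{leaves}. A leaf projects to a lightlike hypersurface along which the line $p$ is parallel. This hypersurface determines $p$, because $\nabla_v\e=v$. Paths tangent to the distribution are those which develop in the light cone of $p$, away from its vertex.

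We consider the following conditions, for all $\ell\in L$ and $v,v'\in F$:
\begin{itemize}
\item[(K)] $Ap\subset p$, \ $\kappa(v,v')p\subset p$, \ and $\kappa(\ell,v)\in p\wedge p^\perp$;
\item[(K$_0$)] $\kappa(v,v')\in p\wedge p^\perp$, \ $\kappa(\ell,v)=0$, \ and the components of $W$ of weight $\geq0$ vanish.
\end{itemize}
Condition (K) implies that the components of positive weight vanish. The condition $\kappa(v,v')p\subset p$ is the vanishing of the Frobenius tensor of the distribution. By the orbit theorem \cite{sussmann}, a set on which it holds, and which is stable under tangent paths, is a union of leaves.

Let $\Lambda$ be the closed set of limits of sequences $x_k$ such that $\lambda_{t_k}(x_k)\to0$ for some times $t_k$. It is empty exactly when $\log\lambda_t(x)$ is bounded on $\R\times M$.

\begin{prop}\label{prop:leaves}
\begin{enumerate}
\item $\Lambda$ is the projection of a compact union of leaves satisfying (K) and (K$_0$).
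\item If $\Lambda=\emptyset$, then $M$ is the projection of a compact union of leaves satisfying (K).
\end{enumerate}
\end{prop}

\begin{proof}
For $f_k=\phi^{t_k}$, the Cartan decomposition of $f_{k*}$ at $x_k$ gives a totally isotropic plane $\Pi_k$, spanned by the two most contracted directions. The map $f_{k*}$ is bounded on $\Pi_k^\perp$.

(1) Call $(x,p,q)$ \textit{collapsing} if $\la q,\e\ra\neq0$ and if it is a limit of triples $(x_k,p_k,q_k)$ with the following properties: $p_k,q_k$ span a totally isotropic plane (also in the limit), $p_k\perp\e$, $f_{k*}$ is bounded on $(p_k,q_k)^\perp$, and $\lambda_k:=\lambda_{f_k}(x_k)\to0$. Let $\cS$ be the closure in $\mathcal C$ of the set of the corresponding pairs $(x,p)$.

\textit{Collapsing triples exist near every point of $\Lambda$.} Take an orthonormal basis $p_k,q_k$ of $\Pi_k$ with $p_k\perp\e$. There is a vector $m_k$ such that
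\begin{equation}\label{eq:collapse}
f_{k*}z=\la q_k,z\ra m_k+O(|z|)\qquad\text{for }z\in p_k^\perp,
\end{equation}
and $|\la q_k,\e\ra m_k|\to\infty$. In the light cone of $p_k$, follow from $\e$ a small arc along which $|\la q_k,\cdot\ra|$ increases to a fixed positive value: first move away from the vertex, then away from the generator through $q_k$. The length of its image tends to $0$, so its endpoint gives a collapsing triple.

\textit{$\cS$ is stable under tangent paths.} It is enough to start from a collapsing triple. The zeros of $\la q,\cdot\ra$ have codimension $n-2\geq2$ in the light cone of $p$, so by approximation we may assume that the development avoids them. Perturb it to a path in the light cone of $p_k$. By \eqref{eq:collapse} the length of its image tends to $0$, and the endpoint is again collapsing.

\textit{The conditions hold.} The singular values of $Df_k$ are comparable to $\lambda_k\mu_k$, $\lambda_k$ and $\lambda_k/\mu_k$, and $\lambda_k\mu_k\to\infty$ by Proposition \ref{prop:growth}. By \eqref{eq:collapse}, $Df_k=O(\lambda_k)$ on $F_k$. So $L_k$ is within $O(1/\mu_k)$ of the most contracted null line, and $Df_k=O(\lambda_k/\mu_k)$ on $L_k$. By invariance of $\kappa$, a component of $W$ of weight $j$ is $O(\lambda_k^2\mu_k^{-j})$. Likewise $\la\kappa(v,v')z,z'\ra$ and $\la\kappa(\ell,v)z,N\ra$ are $O(\lambda_k^2)$, for $z,z'\in(p_k,q_k)^\perp$ and $N\in TM$. This gives (K$_0$), so $\cS$ is a union of leaves. As $Df_k(X)$ is bounded, $X\in F$. The flow therefore preserves each hypersurface together with its parallel line, that is, $Ap\subset p$. Since $A\e\notin\R\e$, the set $\cS$ is compact.

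(2) Now $|f_{k*}\e|\asymp1$. We claim that the second singular value of $f_{k*}$ is bounded. If it tends to infinity, then $\e$ tends to $\Pi_k$, on which $f_{k*}$ tends to $0$. So the error term in \eqref{eq:collapse} is small near $\e$, and $|\la q_k,\e\ra m_k|\asymp1$ with $m_k\to\infty$. The arcs used above again have short images, and they produce a point of $\Lambda$.

Thus, for $t_k\to\infty$, the map $f_{k*}$ is bounded on $p_k^\perp$ by a uniform constant, where $p_k$ now denotes the most contracted line. Let $\cS$ be the compact set of all limits $(x,p)$ of such pairs $(x_k,p_k)$. Clearly $p\perp\e$. If a convergent sequence of endomorphisms stays bounded after conjugation by $f_{k*}$, its limit preserves $p$. This gives $Ap\subset p$, hence $p\neq\R\e$, and also $\kappa(v,v')p\subset p$. The line $L$ is a limit of lines on which $Df_k\to0$, which gives the last part of (K).

Finally, move $p_k$ by $O(\|f_{k*}\|^{-1})$ to make it orthogonal to $\e$. Then $f_{k*}$ is still uniformly bounded on $p_k^\perp$, and paths of a fixed small length in the light cone of $p_k$ have short images. So $\cS$ is stable under tangent paths.
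\end{proof}

We keep the notation $\cS$ in both cases. On a leaf, set $E=p^\perp/p$. By (K), the curvatures of $p$ and $E$ vanish when one argument is in $L$, and the line $\R\e\subset E$ is parallel along $L$. So these bundles and their connections descend to the local quotients of the leaf by $L$.

\subsection{The lightlike locus}\label{ss:axes}

\begin{lem}\label{lem:normal}
Let $(y,p)\in\cS$ with $y\in Z$. Then $p$ is spanned by $A\e$. There is an $A$-invariant orthogonal splitting $\T_y=\T_0\oplus\T_1$, with $\e\in\T_0$, such that $\T_1$ is positive definite and $A$ is invertible on it. Writing $p=A\e$, we have
\[
A|_{\T_0}=p\wedge\zeta,\qquad\text{with }\zeta\in E\text{ and }\la\zeta,\e\ra=1 .
\]
\end{lem}

\begin{proof}
As $X\in F$ is null, it spans $L$, and $A$ preserves the plane $\Pi$ spanned by $\e$ and $p$. The function $\rho=\la A\e,A\e\ra$ is minimal at $y$, so $A^2\e\in\R\e$. Hence the eigenvalues of $A|_\Pi$ are opposite real numbers $\pm a$.

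Suppose $a\neq0$. Over the closure of the orbit, the imaginary eigenvalues of $A$ define a continuous invariant complement of $L$ in $F$. Then $D\phi^t$ is block diagonal, with blocks of size $1$, $\lambda_t$ and $\lambda_t^2$. For each $t$, either it or its inverse is bounded, against Proposition \ref{prop:growth}. So $a=0$ and $A\e$ spans $p$.

Let $\T_0$ be the generalized kernel of $A$. The Hessian of $\rho$ at $y$ is
\begin{equation}\label{eq:hess}
(v,v')\mapsto2\la Av,Av'\ra+2\la\kappa(v',X)v,p\ra,
\end{equation}
and the last term vanishes if $v\in F$. For $v\in F\cap\T_0$ we have $Av\in\Pi$, so $v$ is isotropic for this non-negative form. It thus lies in its kernel, which gives $A^2v=0$ and $Av\in\R p$. The skew-symmetric map induced by $A$ on $(p^\perp\cap\T_0)/p$ then vanishes on a hyperplane, so it is zero.
\end{proof}

The flow acts on the local quotient of the leaf by $L$ and fixes the class of $y$. Put $\hat\zeta=\zeta-\frac12\la\zeta,\zeta\ra\e$. The curves whose developments in $E$ are
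\begin{equation}\label{eq:ray}
\sigma\mapsto\e+\sigma v-\tfrac12\sigma^2\la v,v\ra\hat\zeta,\qquad v\perp\e,\ v\perp\zeta,
\end{equation}
linearize this action. So $Z$ meets the leaf in a closed submanifold tangent to $F\cap\T_0$. We call its connected components \textit{axes}. The spectrum of $A$ is constant on an axis, because the endomorphism induced by $A$ on $E$ is parallel along it.

Near the closure of an axis, the spectral splitting $\T_0\oplus\T_1$ extends smoothly and invariantly. The condition $\e\in\T_0$ defines there a Lorentz submanifold $\A$, tangent to $X$, with $T\A=TM\cap\T_0$ along the axes. The axes are complete hypersurfaces of $\A$ tangent to the kernel of $\theta=g(X,\cdot)$. Hence the closure of an axis contains a \textit{minimal set} $Y$ as in Section \ref{ss:minimal}.

Set $\omega=\la\zeta,\cdot\ra$. For $v$ tangent to an axis, $\nabla_vp=Av=\omega(v)p$. Since $d\theta=2\la A\cdot,\cdot\ra$ and $p/\lambda_t$ is parallel along orbits, we have along the axes
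\[
d\theta=2\omega\wedge\theta,\qquad\log\lambda_t=\int_0^t\omega(X).
\]
Along a path in an axis $\Sigma$, we write $h=\exp\int\omega$. We denote by $\mathrm D$ the transverse Weyl connection, on $T\Sigma/\R X$, for which $h^{-2}g$ is parallel. It is invariant under the flow.

If (K$_0$) holds, then $\omega$ is closed, $E$ is flat, and $h\zeta$ is parallel. If moreover $\zeta$ is null, then $h^{-2}g$ is transversally Euclidean.

\subsection{The shear along an axis}\label{ss:shear}

In this section, $\Sigma\subset Y$ is an axis of dimension $k+1$, and \textit{we assume that $\log\lambda_t$ is bounded on $\R\times\Sigma$}. Choose a null field $N$ tangent to $\A$ with $g(X,N)=1$. Vectors of $T\Sigma$ orthogonal to $N$ are called \textit{horizontal}. For an orbit segment of duration $T$ starting at $y$, define $\eta_T\in\e^\perp\subset E_y$ by
\[
\phi^{-T}_*(\lambda_TN)=N-\eta_T\mod p,\qquad\eta_T=s_T-H_T\e,
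\]
with $s_T$ horizontal. The flow is bounded on $E$, as it preserves $\e$ and $\zeta$ up to bounded factors. Read in a conformal frame of $T\Sigma/\R X$ carried by the flow, $\eta_T$ is an additive cocycle. So $|\eta_T|\lesssim|T|$. If $s_T$ is bounded then so is $D\phi^T$. Hence $|s_T|\to\infty$ uniformly, by Proposition \ref{prop:growth}.

Let the origin of the segment move along a horizontal path $a$. Its end $b=\phi^Ta$ moves horizontally exactly when $T'=\la\eta_T,a'\ra$. Since $|\eta_T|\lesssim|T|$, this equation can be solved along all of $a$, and $\log T$ is Lipschitz. We call this \textit{sliding} the segment. The speed of $b$ is comparable to that of $a$. For a section $\Theta$ of $\T$ along $b$,
\[
\nabla_{a'}(\phi^{-T}_*\Theta)=\phi^{-T}_*(\nabla_{b'}\Theta-T'A\Theta).
\]
Take $\Theta=\lambda_TN$, and use $AN=-\zeta$ modulo $p$ and $\nabla N=-\omega N$ modulo $p^\perp$. We find that, during a slide, $(T,\eta_T)$ solves the linear system
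\begin{equation}\label{eq:system}
d\tau=\la\eta,\cdot\ra,\qquad\nabla\eta=-\omega\,\eta-\la\eta,\cdot\ra\,\zeta,
\end{equation}
up to an error $O(1)$, independent of $T$, in the second equation. If $\eta=s-H\e$, the tangential part of this equation is, modulo $X$,
\begin{equation}\label{eq:screen}
\nabla^g_vs+\omega(v)s+g(s,v)\,\omega^\sharp=Hv,\qquad\text{that is,}\qquad \mathrm D_v(h^2s)=-h^2\la\zeta,\eta\ra v .
\end{equation}

\begin{lem}\label{lem:shear}
Assume that some orbit is relatively compact in $\Sigma$. Then there is a smooth section $\eta_*=s_*-H\e$ over $\Sigma$ such that $\eta_T=T\eta_*+O(1)$ for $T\geq0$, uniformly on compact sets. The field $s_*$ has no zero. On the universal cover of $\Sigma$, there is $\tau>0$ such that $(\tau,\tau\eta_*)$ solves \eqref{eq:system}.
\end{lem}

\begin{proof}
In the bundle of conformal frames of $T\Sigma/\R X$, choose a point $\hat y$ of a compact minimal set at which $\eta_T/T$ converges. It exists by Birkhoff's theorem. By sliding, $\eta_T/T$ converges locally uniformly on $\Sigma$, and the ratios of the durations converge to a positive function $\tau$. The limits solve \eqref{eq:system}.

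The cocycle $r_T=\eta_T-T\eta_*$ is $o(T)$, and a slide transforms it linearly up to a bounded error. Suppose that $r=r_{T_0}(\hat y)$ is very large. Then, from each point of a fixed small neighbourhood of $\hat y$, there starts a segment of duration at most $2T_0$ on which the cocycle is within $|r|/4$ of $r$. The orbit of $\hat y$ returns to this neighbourhood with bounded gaps. Concatenating, we see that $r_T(\hat y)$ grows linearly, a contradiction. So $r_T$ is bounded at $\hat y$, and on compact sets by sliding. Finally $s_*\neq0$, because $|s_T|\to\infty$.
\end{proof}

In the situation of this lemma, sliding also shows that each compact subset of $\Sigma$ lies in a compact invariant one. The metric $g(s_*,s_*)g$ is invariant along $\Sigma$. We call it the \textit{normalized metric}, extend it near the compact set under consideration, and use it until the end of this section. For this metric $\lambda_t=1$ on $\Sigma$, $p=X$, and $\xi:=s_*$ is the unit gradient of $\log\tau$. By \eqref{eq:screen},
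\begin{equation}\label{eq:H}
H=1+2\omega(\xi),
\end{equation}
and the flow $\psi^l$ of $\xi$ dilates the transverse directions orthogonal to $\xi$ at rate $H$. This flow sends orbits of $X$ to orbits of $X$, and multiplies durations by $e^l$ on average. Hence, for every compact $X$-invariant set $C\subset\Sigma$,
\begin{equation}\label{eq:volume}
\operatorname{vol}(\psi^lC)=\int_C\exp\Big(l+(k-1)\int_0^lH\circ\psi^\sigma\,d\sigma\Big).
\end{equation}

We now describe the orbits near $\Sigma$. Parametrize $\A$ near $C$ by $(y,w)\mapsto\exp_y(wN)$.

\begin{lem}\label{lem:drift}
Write $\phi^T(y,w)=(y',w')$. For $y\in C$, $T\geq0$ and $|w|\leq w_0(T)$,
\[
\log\lambda_T(y,w)=\big(TH+O(1)\big)w,\qquad w'=w+\big(T(H+\omega(\xi))+O(1)\big)w^2,
\]
and $y'$ differs from $\phi^Ty$ by $(T\xi+O(1))w$ modulo $X$. The terms $O(1)$ do not depend on $T$.
\end{lem}

\begin{proof}
We have $\phi^T_*N=N+T(\xi-H\e)+O(1)$ modulo $X$. Differentiating $\phi^T_*\e=\lambda_T^{-1}\e$ gives $\phi^T_*N=N'-(N\log\lambda_T)\e$, where $N'=D\phi^T(N)$. The first and last assertions follow. Along $\Sigma$ we have $dw=\theta$, so $\operatorname{Hess}w(v,\cdot)=\omega(v)\theta$ for $v\in T\Sigma$. The conformal change of the Hessian gives
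\[
\operatorname{Hess}(w\circ\phi^T)(N,N)=\operatorname{Hess}w(N',N')+2N\log\lambda_T=2T\omega(\xi)+2TH+O(1).\qedhere
\]
\end{proof}

\subsection{Boundedness of the conformal factor}\label{ss:bounded}

\begin{prop}\label{prop:bounded}
The function $\log\lambda_t(x)$ is bounded on $\R\times M$.
\end{prop}

\begin{proof}
Otherwise there are orbit segments along which $\lambda_t$ goes from $1$ to $\epsilon_k^2$, with $\epsilon_k\to0$. Cut each one at a point where $\lambda_t=\epsilon_k$. These points accumulate on $\Lambda\cap Z$. Proposition \ref{prop:leaves}(1) then gives a minimal set $Y\subset\Lambda\cap Z$ along which (K$_0$) holds. We exclude the three possibilities for $Y$.

\textit{The set $\Lambda\cap Z$ contains no non-empty open subset $O$ of $\A$.} If it did, the leaves through $O$ would fill an open set $U\subset\Lambda$, since $p=A\e$ is smooth on $O$. As $\rho=0$ on $O$, the bundle $\T_0$ is the generalized kernel of $A$ there. Let $\e_0$ be the component of $\e$ in the generalized kernel, and $X_0$ the vector defined by $A\e_0$. By (K$_0$), the action of $A$ on $p\oplus E$ is parallel along leaves. So $X_0$ spans $L$ on $U$, after shrinking $U$.

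The spectrum of $A$ is constant on orbits. Thus $X_0$ is a bounded invariant field on the orbits of $U$, and $|X-X_0|\lesssim\lambda_t(x)$ at $\phi^tx$. Let $x_k\to x\in U$, with $\lambda=\lambda_{t_k}(x_k)\to0$. Since $X$ has no zero, $D\phi^{t_k}$ has size $1$ on $L$. It therefore has size $\lambda$ on $F/L$ and $\lambda^2$ on $TM/F$. So the components of $W_{x_k}$ of weight $-1$ are $O(\lambda^3)$, and these components vanish on $U$. Those of weight $-2$ are then $O(\lambda^4)$. Hence $U$ is flat, a contradiction. In particular, $Y$ is not open.

\textit{$Y$ is not exceptional.} If it were, the zeros of $\rho$ on a transversal would not be isolated, and \eqref{eq:hess} would give $\la\zeta,\zeta\ra=0$. By Lemma \ref{lem:arms}, a border leaf with the transverse metric $h^{-2}g$ would satisfy the hypotheses of Proposition \ref{prop:ends}. This contradicts Duminy's theorem.

\textit{$Y$ is not a compact axis $\Sigma$.} We first check that $\log\lambda_t$ is bounded on $\Sigma$. If $\zeta$ is not null, then $\omega$ is exact because $h\zeta$ is parallel. If $\zeta$ is null, the holonomy of the orbits consists of Euclidean similarities, of ratio $\lambda_t$. Suppose that $\lambda_t$ becomes very small on some segment, and mark the last time at which it equals $2^{-j}$, for each $j$. Two marked points are very close. The holonomy from the first to the second never expands on the way, so it is defined on a ball of uniform radius, and it contracts by at least $1/2$. Its fixed point is a periodic orbit with $\lambda_T<1$. There $D\phi^T$ is block triangular, with blocks of size $1,\lambda_T,\lambda_T^2$. Its powers are bounded, against Proposition \ref{prop:growth}.

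So Section \ref{ss:shear} applies, and we use the normalized metric. Put $\zeta'=\zeta+\xi-H\e$. By \eqref{eq:system}, $h\tau\zeta'$ is parallel, as is $h\zeta$. The closed form $d\log\tau$ has no zero on the compact manifold $\Sigma$, so it is not exact. The holonomy of some loop therefore multiplies these two vectors by distinct positive numbers. Consequently either both are null, or one of them is null and they are orthogonal. By \eqref{eq:H},
\[
\la\zeta,\zeta'\ra=\la\zeta,\zeta\ra-\tfrac12(1+H),\qquad\la\zeta',\zeta'\ra=\la\zeta,\zeta\ra-H .
\]
Thus $H$ is constant, equal to $0$, $1$ or $-1$. Formula \eqref{eq:volume} with $C=\Sigma$ forces $H=-1$, and then $\omega(\xi)=-1$.

Fix $T$ large. By Lemma \ref{lem:drift}, for small $w>0$,
\[
-1.1\,Tw\leq\log\lambda_T\leq-0.9\,Tw,\qquad-2.2\,Tw\leq\log(w'/w)\leq-1.8\,Tw .
\]
Along the $\phi^T$-orbit of such a point $x$, we get $w_j\to0$, $\lambda_{jT}(x)\to0$ and $w_j\lesssim\lambda_{jT}(x)^{3/2}$. On $\A$ we have $0\leq\rho\lesssim w^2$. Hence $\lambda_{jT}(x)^2\rho(x)\lesssim\lambda_{jT}(x)^3$, and $\rho(x)=0$. So $\Lambda\cap Z$ contains an open subset of $\A$, which we have excluded.
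\end{proof}

\subsection{Proof of Theorem \ref{thm:locus}}\label{ss:locus}

By Propositions \ref{prop:bounded} and \ref{prop:leaves}(2), every point of $Z$ lies on an axis. We show that each minimal set $Y$ is open in its manifold $\A$. Near $Y$ we have $Z\subset\A$, so $Y$ is then open in $Z$. As every axis accumulates on a minimal set, $Z$ is then a finite union of minimal sets, which proves the theorem.

Suppose that $Y$ is not open. Let $\Sigma$ be $Y$ if it is a compact axis, and a border leaf otherwise. Along an orbit, the function $h$ of Lemma \ref{lem:arms} changes by the bounded factor $\lambda_t$. So the orbits are relatively compact in $\Sigma$, and Lemma \ref{lem:shear} applies. Write $g$ as $\chi^2$ times the normalized metric. Then $\chi\gtrsim1$, because $|\eta_T|\lesssim T$.

We claim that along every segment of an orbit of $\xi$, from $y$ to $y'=\psi^ly$,
\begin{equation}\label{eq:bounded}
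\exp\Big(\int_0^lH\Big)\,\frac{\chi(y')}{\chi(y)}\asymp1,
\end{equation}
with constants independent of the segment. We may assume $l>0$. Choose $T$ large, then $w>0$ small, and iterate $\phi^T$ from $(y,w)$. The holonomy of the orbits of $X$ in $\Sigma$ is isometric and preserves $\xi$ and $H$. By Lemma \ref{lem:drift}, modulo these orbits, the iterates form an Euler scheme for $\xi$, with step $Tw$ and relative error $O(1/T)$. Up to time $l$, the coordinate $w$ changes by a bounded factor. The normalized conformal factor accumulated at time $l$ is therefore as close as we wish to $\exp\int_0^lH$. Proposition \ref{prop:bounded} gives the claim.

By \eqref{eq:H} and \eqref{eq:bounded}, the function $h^2$ associated with $g$ is multiplied along this segment by a number comparable to $e^{-l}\chi(y')/\chi(y)$. For $l\leq0$ and $y$ in a compact set, this number is bounded below. By Lemma \ref{lem:arms}, the backward $\xi$-orbits of a compact set thus stay in a compact set. There $\chi\asymp1$, so $\int_0^lH$ is bounded.

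Let $C\subset\Sigma$ be a compact $X$-invariant set with non-empty interior. For $l\leq0$, the maps $\psi^l|_C$ are uniformly bi-Lipschitz transversally to $X$. So the $X$-invariant sets $\psi^lC$ contain balls of a fixed radius. But their volume tends to $0$ as $l\to-\infty$, by \eqref{eq:volume}. This contradiction proves Theorem \ref{thm:locus}.

\subsection{Construction of the invariant metric}\label{ss:metric}

Let $Y$ be a component of $Z$. The leaves through $Y$ foliate a neighbourhood of it. Call \textit{normal rays} the paths in these leaves which start on $Y$, are tangent to a fixed complement of $L$ in $F$, and have a development \eqref{eq:ray} with $v\in\T_1$. Modulo $L$ they are permuted by the flow, and they parametrize a neighbourhood of $Y$. The null vector \eqref{eq:ray} carries a metric from the origin of the ray to each of its points.

\textit{It is enough to find a smooth invariant metric along $Y$.} Indeed, extend it along the normal rays, and along $L$ by the connection of $E$. This gives a smooth invariant metric $g_1$ near $Z$. The function $g_1(X,X)$ is invariant and vanishes exactly on $Z$. A cut-off of this function glues $g_1$ to $g/\rho$, and Theorem \ref{thm:main} follows.

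A \textit{scale} is a pair $(y,r)\in Y\times\R_{>0}$. It stands for the metric $r^{-2}g_y$, or for the null vector $\e/r$. The flow acts on scales by $(y,r)\mapsto(\phi^ty,\lambda_tr)$. The tangent space to the cone of scales is $\e^\perp\cap\T_0$, and the flow is tangent to $p$. We look for a smooth invariant section $y\mapsto(y,r(y))$.

\subsubsection{Invariant functions of the scale}

On the leaves through $Y$, with $N$ transverse to $F$, consider successively:
\begin{itemize}
\item $K_0$, the action of $\kappa|_{F\times F}$ on $p\oplus E$;
\item $K_1=\kappa|_{F\times F}$;
\item $K_2$, the action of $\kappa(\cdot,N)|_F$ on $E$;
\item $K_3=\kappa(\cdot,N)|_F$.
\end{itemize}
If they all vanish, so does $W$.

\begin{lem}\label{lem:basic}
On an open set where $K_0,\dots,K_{j-1}$ vanish, $K_j$ is a tensor on the bundles $p$, $E$, $F/L$ and $TM/F$, which is constant along $L$.
\end{lem}

\begin{proof}
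For $j=0$, this holds because $p$ and $E$ descend to the quotients by $L$. For $j\geq1$, we may work at a point where the one-parameter family of leaves foliates an open subset of $M$. Such points are dense in each leaf, since the variation of the leaf is nowhere zero in $\mathcal C$ and a hypersurface determines its line $p$. Choose a local metric for which $p\subset TM$. Then $L$ and $F$ are parallel along $F$.

Since $W$ is trace-free, $K_0=0$ means that its components of weight $0$ vanish. So $W(\ell,v,\cdot,\cdot)=0$ for $\ell\in L$ and $v\in F$, and taking the divergence gives $\kappa(\ell,v)=0$. By the Bianchi identity, $\kappa|_{F\times F}$ is parallel along $L$. If also $K_1=0$, the components of weight $-1$ vanish. Then $W(\ell,\cdot,\cdot,\cdot)=0$, the divergence gives $\kappa(\ell,\cdot)=0$, and all of $\kappa$ is parallel along $L$. In particular it kills $p$, and the cases $j=2,3$ follow.
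\end{proof}

A scale $(y,r)$ defines Euclidean norms on $p$ and $E$ at $y$, by means of $A\e/r$, $\e/r$ and $r\hat\zeta$. Carry these norms and the metric along the normal rays. Let $k_j(y,r)$ be the mean of $|K_j|^2$ at parameter $\sigma=1$, over all $v\in\T_1$ with $\la v,v\ra\leq r^2$. If $\T_1=0$, this is the value at $y$. Set
\[
\Psi_j(y,r)=\int_0^rk_j(y,r')\,\frac{dr'}{r'} .
\]
These functions are smooth where the rays exist, in particular for small $r$. They are non-decreasing in $r$ and tend to $0$ with $r$. Fix an invariant open set of small scales which contains all sufficiently small ones, as Proposition \ref{prop:bounded} allows. Let $O_j$ be the interior of the subset where $\Psi_0,\dots,\Psi_{j-1}$ vanish. By Lemma \ref{lem:basic}, $\Psi_j$ is invariant on $O_j$.

\subsubsection{The limit shears}

For $y\in Y$, let $\V_y$ be the space of those $\eta=s-H\e$, with $s$ horizontal, whose transport by \eqref{eq:system} along every horizontal path has the two following properties:
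\begin{enumerate}
\item $h^2\la\zeta,\eta\ra$ is constant;
\item $d\Psi_j(\eta)=0$ on $O_j$, for each $j$.
\end{enumerate}
These conditions are linear and depend smoothly on $y$. So $\dim\V_y$ is upper semi-continuous. It is constant on axes, which are dense. Hence $\V$ is a smooth invariant vector bundle.

\begin{lem}\label{lem:limit}
If $T_k\to\infty$ and $y_k\to y$, every limit of $\eta_{T_k}(y_k)/|\eta_{T_k}(y_k)|$ lies in $\V_y$.
\end{lem}

\begin{proof}
Since $|\eta_T|\to\infty$, it is enough to check (1) and (2) for $\eta_T$ during a slide, up to bounded errors. Modulo $p$, the vector $N-\eta_T$ is the pull-back of a bounded vector. So $d\Psi_j(\eta_T)=O(1)$ on $O_j$.

Locally on $Y$ we can choose $h$ so that $\theta/h^2$ is closed. Then $X$ is parallel for $h^{-2}g|_Y$, and $h$ is unique up to a factor which is constant on axes. Make such a choice near each of the two paths of the slide. For these metrics, the conformal factor of the flow from one path to the other is constant on axes. So is its logarithmic derivative along $h^2N$, which equals $-h^2\la\zeta,\eta_T\ra+O(1)$.
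\end{proof}

By (1) and the density of axes, the form $\la\zeta,\cdot\ra$ is non-zero either on every fibre of $\V$ or on none.

\subsubsection{First case: $\la\zeta,\cdot\ra$ is non-zero on every fibre}

We claim that $\e\notin\V_y$ for all $y$. If $\e\in\V_y$, then by \eqref{eq:screen} and (1), its transport along the $\mathrm D$-geodesics from $y$ generates the radial dilation of scales, which contracts to $(y,0)$. By (2), $\Psi_0$ vanishes at small scales near $y$ in its axis. Each nearby axis also contains a point near $y$ at which $\e\in\V$: transport an element of $\V$ close to $\e$ along a geodesic, until the affine field $h^2s$ vanishes. So $\Psi_0$ vanishes on a neighbourhood of $(y,0)$. The same argument applies in turn to $\Psi_1,\Psi_2,\Psi_3$. Thus $M$ is flat near $y$, a contradiction.

So $\V$ is positive definite. The norm $u(y)$ of $\la\zeta,\cdot\ra$ on $\V_y$ is a smooth positive function. Since $\phi^t_*\zeta=\lambda_t\zeta$, we have $u\circ\phi^t=u/\lambda_t$. The section $r=1/u$ is invariant, as required.

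\subsubsection{Second case: $\la\zeta,\cdot\ra$ vanishes on $\V$}

By Lemma \ref{lem:limit}, we now have $\la\zeta,\eta_T\ra=o(|s_T|)$ uniformly. Call \textit{$\mathrm D$-length} of a horizontal path $a$ the integral $\int|a'|_g/h$, with $h=1$ at the origin.

\begin{lem}\label{lem:exponent}
Along horizontal paths of length $l$, we have $\int\omega=o(l)$ uniformly.
\end{lem}

\begin{proof}
We first show that $\eta_T=o(T)$ uniformly. Otherwise $\eta_{T_k}(y_k)/T_k$ converges to a non-zero element $s-H\e$ of some $\V_y$. By sliding, it extends along horizontal paths to a solution of \eqref{eq:system} with $\tau\geq0$ and with $h^2s$ parallel. Along the $\mathrm D$-geodesic directed by $-s$, the function $\tau$ decreases linearly in $\mathrm D$-length. So this geodesic has finite $\mathrm D$-length.

Let $\gamma_k$ be the null geodesic of $Y$ tangent to $N$ at $\phi^{T_k}y_k$. Put $a_k(t)=\phi^{-T(t)}\gamma_k(t)$, where $T(0)=T_k$ and $T(t)$ is chosen so that $a_k'\perp N$. Then $a_k'=-\lambda_T^{-2}g(X,\gamma_k')\,s_T+O(1)$ and $|T'|\lesssim|a_k'|^2\lesssim T|a_k'|$. So on any fixed length of $a_k$, the duration $T$ tends to infinity with $k$, and the range of $t$ tends to $0$.

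Modulo $X$, the curve $a_k$ is locally a null geodesic. In the local metrics for which $X$ is parallel, the horizontal velocity $v$ of a geodesic with $g(X,\gamma')=1$ satisfies $\mathrm D_tv=O(1+|v|)$. So the curves $a_k$, parametrized by length, converge to our $\mathrm D$-geodesic. The curve of scales $(a_k,1/\lambda_T)$ is tangent to $N-\eta_T+O(1)$ modulo $p$. Pairing with $\zeta$ gives
\[
\omega(a_k')+(\log\lambda_T)'=O\big(1+|\la\zeta,\eta_T\ra|\big)=o(|a_k'|),
\]
for any smooth extension of $\omega$ to $TY$. By Proposition \ref{prop:bounded}, $h\asymp1$ on the limit geodesic. Its $\mathrm D$-length is thus infinite, a contradiction.

Now fix $\epsilon>0$, and slide a segment along a horizontal path of length $l$. If $T_0$ is large, then as long as $T\geq T_0$, both $\log T$ and, by \eqref{eq:screen}, $\log(h|s_T|_g)$ are $\epsilon$-Lipschitz. Start with $T=T_0e^{\epsilon l}$. Then $1\leq|s_T|_g\leq T_0e^{2\epsilon l}$ throughout, so $|\log h|\leq3\epsilon l+\log T_0$.
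\end{proof}

Let $\Psi$ be the first of the functions $\Psi_j$ which is not identically zero, each being considered on its whole domain. It exists because no neighbourhood of $Y$ is flat, and it is locally invariant. The set $O$ of points $y$ such that $\Psi(y,\cdot)\not\equiv0$ is open and non-empty.

A normal ray on which $K_0=0$ exists for all $\sigma$. Indeed, $A$ is then parallel on $E$ along it. If the vector \eqref{eq:ray} is transported to $\e/h$, we get $\rho=h^2\sigma^2\la Av,Av\ra$, which bounds $h$, and hence the speed of the ray. So $\Psi(y,\cdot)$ becomes positive before it ceases to be defined. By compactness, given $r_1$ there is $\epsilon>0$ such that, for every $y$, the function $\Psi(y,\cdot)$ either is defined up to $r_1$ or exceeds $\epsilon$. Compose $\Psi$ with a smooth non-decreasing function which vanishes only at $0$ and is constant on $[\epsilon,\infty)$. We obtain a smooth, locally invariant function $\bar\Psi$ on $\{r<r_1\}$, positive wherever $\Psi$ is positive or undefined. Since $r_1$ is arbitrary, $O$ is invariant.

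Let $R(y)\in(0,\infty]$ be the infimum of the $\mathrm D$-lengths of the horizontal paths of infinite length starting at $y$. By Ascoli's theorem, it is attained when finite, and $R$ is lower semi-continuous and bounded below. By sliding, $R\circ\phi^t=\lambda_tR$.

\textit{Every $y$ is joined to $O$ by a horizontal path of $\mathrm D$-length less than $R(y)$.} Since axes are dense and $Y$ is compact, every point is joined to $O$ within some $\mathrm D$-length $C$. So we may assume $R(y)<\infty$. Take an infinite path realizing $R(y)$. At its point $x$, the remaining $\mathrm D$-length is $d=R(x)/h$. If $R(x)>C$ for some $x$, we are done. Otherwise $d'=-1/h\leq-d/C$. Then $d$, and with it $1/h$, decreases exponentially, against Lemma \ref{lem:exponent}.

For $r<R(y)$, consider the horizontal broken $\mathrm D$-geodesics from $y$ with $m$ pieces and total $\mathrm D$-length at most $r$. They are parametrized by their developments $(v_1,\dots,v_m)$, with $\sum|v_i|_g\leq r$. Let $\Phi(y,r)$ be the mean of $\bar\Psi(x,C_1hr)$ over them, where $x$ is the endpoint. By the previous paragraph and compactness, we can choose $m$ and $C_1$, and then $r_1$, so that for each $y$ the function $\Phi(y,\cdot)$ becomes positive at some bounded $r<R(y)$. Once positive, it stays so. By Proposition \ref{prop:bounded}, we can take $r_1$ so large that $\Phi$ is defined and invariant along the whole orbits of the scales involved. For small $\epsilon'>0$, the equation
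\[
\int_0^{r}\Phi(y,r')\,\frac{dr'}{r'}=\epsilon'
\]
then has a unique solution $r(y)$. It is smooth by the implicit function theorem, and invariant by uniqueness. This completes the proof of Theorem \ref{thm:main}.

\end{document}
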